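\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lcond}{\lambda_{\rm cond}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ol}{\overline}

\begin{document}

\title{Approximate Counting for the Hard-core Model on $G(n,d/n)$\\ up to the Condensation Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic fully polynomial-time approximation scheme for the partition function of the hard-core model on $G(n,d/n)$. It works for every large $d$ and every fugacity below the condensation threshold, which we show to be $(e^2/2+o_d(1))\,d/\log d$. A randomised version has a running time whose exponent is an absolute constant.

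Deterministic algorithms for this model were known up to the uniqueness threshold, which is about $e/d$. Our range reaches independent sets of asymptotically maximum size. It includes the shattered phase, where local Markov chains mix exponentially slowly and no efficient algorithm is known to find even one independent set of typical size. For the hard-core model with large $d$, this answers the counting part of a question of Chen, Wang and Zhang.

The algorithm uses neither sampling from the model nor zero-freeness. We show that Weitz's recursion contracts in mean square over the random graph, except in one unstable direction, and we remove that direction by a Newton step.
\end{abstract}

\section{Introduction}

The hard-core model with fugacity $\lambda>0$ gives each independent set $I$ of a graph $G$ a probability proportional to $\lambda^{|I|}$. The normalising constant $Z_G(\lambda)$ is the \emph{partition function}. We ask for which $\lambda$ it can be approximated in polynomial time when $G$ is the sparse random graph $G(n,d/n)$.

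For worst-case graphs of maximum degree $\Delta$, the answer is the tree uniqueness threshold $\lambda_c(\Delta-1)$, where $\lambda_c(z)=z^z/(z-1)^{z+1}\sim e/z$ \cite{Wei06,Sly10,SS14}. On $G(n,d/n)$ the maximum degree is unbounded, but the expected degree can take its place. For $\lambda<\lambda_c(d)$, Sinclair, Srivastava, \v{S}tefankovi\v{c} and Yin \cite{SSSY17} gave a deterministic approximation scheme, and Bez\'akov\'a, Galanis, Goldberg and \v{S}tefankovi\v{c} \cite{BGGS22} gave a fast sampler. Efthymiou and Feng \cite{EF23} proved that Glauber dynamics mixes in time $n^{1+o(1)}$ in the same range. They suggested that above $\lambda_c(d)$ only weaker guarantees would be available.

It has since become clear that uniqueness is not the barrier on random graphs. Glauber dynamics mixes rapidly on random $d$-regular graphs for $\lambda=O(d^{-1/2})$ \cite{CCC25,GJM26}, and beyond uniqueness on $G(n,d/n)$ as well \cite{Sch26}. Markov chains do meet a barrier later. Once the density of a typical independent set exceeds $(1+o_d(1))\log d/d$, these sets shatter into exponentially many clusters and the Metropolis process mixes exponentially slowly \cite{CE15}. Low-degree polynomial algorithms cannot even find an independent set of such density \cite{Wein22}. This is only half of the maximum density \cite{Fri90}. The Gibbs distribution is predicted to stay spread over exponentially many clusters up to a much later point, the \emph{condensation threshold} \cite{KMR07}.

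Counting can go further than known samplers. Bencs, Huang, Lee, Liu and Regts showed this for mean-field spin glasses, by locating the complex zeros of the partition function with a second moment argument \cite{BHL25}. They also treated the antiferromagnetic Ising model on random regular graphs \cite{BHL26}. The work closest to ours is that of Chen, Wang and Zhang \cite{CWZ26}. They prove zero-freeness and obtain deterministic counting algorithms for the hard-core model and other spin systems on random \emph{regular} graphs, throughout the replica symmetric regime. They ask whether this extends to $G(n,d/n)$. They also ask whether, on regular graphs, the exponent of $n$ in the running time can be made independent of the parameters.

The zero-freeness statement does not extend as it stands. For each fixed $k\ge3$, the graph $G(n,d/n)$ typically has a component that is a star with $k$ leaves. Its partition function $(1+z)^k+z$ vanishes somewhere in $(-\log k/k,0)$. So no neighbourhood of $[0,\lambda]$ that is independent of $n$ is free of zeros. In addition, the marginals on $G(n,d/n)$ vary from vertex to vertex and depend on the graph at all distances.

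We show that the counting statement does extend. For all large $d$ there is a deterministic approximation scheme on $G(n,d/n)$ at every fugacity below the condensation threshold $\lcond(d)\sim e^2d/(2\log d)$. This enlarges the range of \cite{SSSY17} by a factor of order $d^2/\log d$. With randomness, the exponent in the running time is an absolute constant. We do not obtain a sampler, we do not treat small $d$, and we prove no hardness above $\lcond(d)$.

The algorithm is built on Weitz's recursion \cite{Wei06}. We analyse it in mean square over the graph by exposing one vertex at a time, as in the cavity method \cite{Tal11}. An algorithmic cavity method for mean-field models appears in \cite{SZ26}. Our estimate of the free energy follows Frieze's combination of the second moment with concentration \cite{Fri90}. The idea of using the randomness of the input in place of coins goes back at least to \cite{GW02}. The new ingredients are described in Section~\ref{sec:approach}.

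\section{Results}

For a graph $G=(V,E)$ and $\lambda>0$, let
\[
Z_G(\lambda)=\sum_{I\text{ independent}}\lambda^{|I|},\qquad \mu_{G,\lambda}(I)=\lambda^{|I|}/Z_G(\lambda).
\]
Throughout, $d\ge d_0$ is fixed, where $d_0$ is a large absolute constant, and $n\to\infty$. In algorithmic statements $d$ and $\lambda$ are rational. Define $W=W(\lambda)$ and $\alpha=\alpha(\lambda)$ by
\[
We^W=d\lambda,\qquad \alpha=W/d.
\]
In the range we consider, a sample from $\mu_{G,\lambda}$ has about $\alpha n$ vertices (Lemma~\ref{lem:structure}).

\subsection{The Condensation Threshold}
Condensation means that a single cluster carries more than an exponentially small part of the measure. Two independent samples may then nearly coincide. We take this as the definition. Let $b=\log d/d$, which is about half of the independence ratio.

\begin{definition}
The model is \emph{uncondensed} at $\lambda$ if there is $c>0$ such that $\Pr[\,|I\cap J|\ge bn\,]\le e^{-cn}$ for all large $n$. Here $G\sim G(n,d/n)$, and $I,J$ are independent samples from $\mu_{G,\lambda}$. Let $\lcond(d)$ be the supremum of those $\lambda$ for which the model is uncondensed on all of $(0,\lambda]$.
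\end{definition}

Let $\lambda_*$ solve $\lambda W(\lambda)=e^2d$. Equivalently, $\alpha(\lambda_*)$ solves $\log a+da/2=1$, which is the usual first moment bound on the independence ratio.

\begin{theorem}\label{thm:cond}
For $d\ge d_0$ we have $|\log(\lcond(d)/\lambda_*)|\le d^{-1/5}$. In particular,
\[
\lcond(d)=\Big(\frac{e^2}{2}+o_d(1)\Big)\frac{d}{\log d}.
\]
\end{theorem}

\subsection{Approximate Counting for the Hard-core Model}
The following is our main result.

\begin{theorem}\label{thm:main}
For $d\ge d_0$ and $0<\lambda<\lcond(d)$, there are a constant $A=A(d,\lambda)$ and a deterministic algorithm such that the following holds with probability $1-o(1)$ over $G\sim G(n,d/n)$.

For every $\eps\in(0,1)$, on input $(G,\eps)$ the algorithm runs in time $(n/\eps)^{A}$ and outputs $\hat Z$ with
\[
e^{-\eps}Z_G(\lambda)\le\hat Z\le e^{\eps}Z_G(\lambda).
\]
\end{theorem}

The case $\lambda=1$ counts all independent sets. For $\lambda=d^{s}$ with $0<s<1$, the typical density is $(1+s+o_d(1))\log d/d$. So the theorem covers the densities to which the hardness results of \cite{CE15,Wein22} apply.

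\begin{theorem}\label{thm:rand}
There is an absolute constant $A_0$ with the following property. For $d\ge d_0$ and $0<\lambda<\lcond(d)$, there are $c>0$ and a randomised algorithm such that the following holds with probability $1-o(1)$ over $G\sim G(n,d/n)$.

For every $\eps\in(e^{-cn},1)$, the algorithm runs in time $(n/\eps)^{A_0}$. With probability at least $3/4$ it outputs $Z_G(\lambda)$ to within a factor $e^{\pm\eps}$.
\end{theorem}

\subsubsection*{Notation}
Let $V=[n]$, and let $U-v=U\setminus\{v\}$, whether or not $v\in U$. Set
\[
\Lambda=2\log d,\qquad \theta=d^{-1/12}.
\]
All fugacities below are at most $d$, so $W\le\Lambda$. The letter $C$ denotes absolute constants. The letter $\nu$ denotes a quantity that is $O(e^{-cn})$ for some $c>0$, where $c$ and the implied constant may depend on $d$ and $\lambda$. Both letters may change from line to line. For a random variable $X$ we write $\|X\|=(\E X^2)^{1/2}$.

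From now on the edge probability is $p=1-e^{-d/n}$. The $\chi^2$-divergence between this law and $G(n,d/n)$ is $O(1/n)$ in both directions. Hence the two laws have the same events of probability $o(1)$, and the same events of exponentially small probability.

\subsection{From Marginals to the Partition Function}
Let $p_v(\lambda)=\mu_{G,\lambda}(v\in I)$. Both algorithms come from the following result.

\begin{theorem}\label{thm:marg}
Let $d\ge d_0$ and $\lambda<\lcond(d)$. There are $c>0$, a deterministic algorithm and a randomised algorithm such that the following holds for all large $n$. Given $G$, a fugacity $\lambda'\le\lambda$ and an integer $1\le t\le cn$, each algorithm outputs $(\hat p_v)_{v\in V}$ with
\[
\E\,\frac1n\sum_{v}\big(\hat p_v-p_v(\lambda')\big)^2\le d^{\,C-t/10}.
\]
If the maximum degree $\Delta$ satisfies $\Delta!\le n^2$, the running time is at most $n^CX$. Here $\E X\le e^{2dt}$ for the deterministic algorithm and $\E X\le d^{Ct}$ for the randomised one.
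\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:rand}]
We may assume that $\eps$ is a power of $1/2$. Let $\lambda_0=\eps/(4n)$, so that $0\le\log Z_G(\lambda_0)\le\eps/4$. The function
\[
\frac{\mathrm d}{\mathrm ds}\log Z_G(e^s)=\sum_v p_v(e^s)
\]
is nondecreasing and takes values in $[0,n]$. So a Riemann sum of mesh at most $\eps/(4n)$ approximates its integral over $[\log\lambda_0,\log\lambda]$ to within $\eps/4$. This interval has length at most $n/\eps$.

Choose $t=O(\log(n/\eps)/\log d)$ so that $d^{C-t/10}\le(\eps/n)^{10}$. If $t>cn$, then enumerating all vertex sets takes time $(n/\eps)^{A(d,\lambda)}$. This case does not arise in Theorem~\ref{thm:rand}, once the constant $c$ there is small enough.

Otherwise, replace each marginal in the Riemann sum by its estimate. The expected absolute change is at most $(n/\eps)\cdot n\cdot(\eps/n)^5=\eps(\eps/n)^3$. By Markov's inequality, outside an event of probability $O(\eps/n)$, the change is at most $\eps/4$ and the sum of the variables $X$ is at most $n/\eps$ times its mean. These failure probabilities sum to $O(1/n)$ over all $\eps$. Also $\Delta!\le n^2$ with probability $1-o(1)$, because $\Delta\le(1+o(1))\log n/\log\log n$. This proves Theorem~\ref{thm:main}.

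For Theorem~\ref{thm:rand}, note that $d^{Ct}\le(n/\eps)^{C'}$ with $C'$ absolute. Stop the algorithm at its time bound, and apply Markov's inequality to the failure probability conditional on $G$.
\end{proof}

\section{Our Approach \& Contributions}\label{sec:approach}

Fix $\lambda<\lcond(d)$. All estimates below hold uniformly over the fugacities in $(0,\lambda]$, and we write $\lambda$ for any one of them.

\subsection{Weitz's Recursion in Mean Square}
Let $Z(U)$ be the partition function of $G[U]$, and put
\[
x(U,v)=\log Z(U)-\log Z(U-v)\in[0,\Lambda].
\]
Then $1-e^{-x(U,v)}$ is the probability that $v$ is occupied in $G[U]$.

A \emph{field} is a function $f(U,v)$ of $U\subseteq V$ and $v\in V$ that vanishes for $v\notin U$ and depends on $G$ only through $G[U]$. Examples are $x$ and $\one(U,v)=1[v\in U]$. Let
\[
F(y)=\log\big(1+\lambda e^{-\max\{y,-1\}}\big).
\]
This function is $1$-Lipschitz and takes values in $[0,\Lambda]$. For $v\in U$, let $Tf(U,v)$ be the average of
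\begin{equation}\label{eq:T}
F\Big(\sum_{i=1}^k f(U-v-u_1-\dots-u_{i-1},\,u_i)\Big)
\end{equation}
over all orderings $u_1,\dots,u_k$ of the neighbours of $v$ in $U$. When $f=x$ the sum telescopes, and \eqref{eq:T} equals $x(U,v)$ for every ordering. Thus $Tx=x$.

Typically the sum in \eqref{eq:T} is close to $W$, where $F'\approx-\alpha$. Errors that average to zero over the vertices are therefore multiplied by about $\alpha\sqrt d\ll1$. The average error is multiplied by about $-W$, and this is what defeats the plain recursion beyond uniqueness. Our norm treats the two kinds of error separately. For a field $f$, let
\[
\bar f(U)=\frac1n\sum_{u\in V}f(U,u),\qquad |f|_U^2=d^{6/5}\,\ol{f^2}(U)+d^2\,\bar f(U)^2 .
\]
The only fact we need about the Gibbs distribution is the following. It is proved in Section~\ref{sec:cond}.

\begin{theorem}[Regularity]\label{thm:reg}
There is $\eta=\eta(d,\lambda)\in(0,d^{-20})$ such that every fixed $U$ with $|U|\ge(1-\eta)n$ satisfies $|x-\alpha\one|_U\le\theta$ with probability $1-\nu$.
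\end{theorem}

We call $U$ \emph{large} if $|U|\ge(1-\eta)n$. We call it \emph{regular} if it is large and $|x-\alpha\one|_U\le\theta$.

Errors are averaged over a random set $\bU$, independent of everything else. Let $\gamma=d^{-3}$. Draw $j\ge0$ with probability $\gamma(1-\gamma)^j$, and delete $j$ independent uniform vertices from $V$, allowing repetitions. Then $\bU$ is regular with probability $1-\nu$, and $\Pr[\bU=V]\ge\gamma$. Put
\[
\|f\|_*^2=\E|f|_{\bU}^2,\qquad \cE(f)=\E\min\{|f-x|_{\bU},\theta\}^2 .
\]

We use the following \emph{cavity experiment} throughout. Draw independently $\bU$, a uniform vertex $v$, the edges not incident to $v$, a number $K\sim\mathrm{Poisson}(d)$, and uniform vertices $u_1,u_2,\dots\in V$. Join $v$ to $u_1,\dots,u_K$, ignoring loops and repetitions. The resulting graph has the law of $G$ and is independent of $(\bU,v)$. Given the graph, the neighbours of $v$ first appear in a uniformly random order. Let
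\[
U_i=\bU-v-u_1-\dots-u_{i-1},\qquad \Sigma f=\sum_{i\le K}f(U_i,u_i).
\]
On the event $v\in\bU$ we have $x(\bU,v)=F(\Sigma x)$ and $Tf(\bU,v)=\E[F(\Sigma f)\mid G,\bU,v]$.

The set $U_i$ arises from $\bU$ by $i$ further uniform deletions, and it is independent of the edges that avoid $v$. Hence every nonnegative function $h(U,u)$ that depends on $G$ only through $G[U]$ satisfies
\begin{equation}\label{eq:dom}
\E[h(U_i,u_i)\mid K]\le(1-\gamma)^{-i}\,\E\bar h(\bU).
\end{equation}

\subsection{A Newton Step for the Average Error}
Let $\cH$ be the Hilbert space of functions $h(U)$ that depend on $G$ only through $G[U]$, with norm $\|h\|=\|h(\bU)\|$. Define
\[
Dh(U)=\frac1n\sum_{w\in V}h(U-w).
\]
By Jensen's inequality and \eqref{eq:dom}, $\|D\|\le(1-\gamma)^{-1/2}\le1+\gamma$. We will see that $T$ acts on the average error approximately as $-\alpha\Theta(D)$, where
\[
\Theta(z)=dz\int_0^1e^{-ds(1-z)}\,\mathrm ds .
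\]
This operator need not be a contraction. However, $P(D)$ has a small inverse, where $P=1+\alpha\Theta$. Let $Q$ be the Taylor polynomial of $1/P$ at $0$ of degree $L=\lceil d^3\rceil$, and write $Q(z)=1+\sum_{j=1}^Lq_jz^j$.

\begin{lemma}\label{lem:symbol}
We have $|q_j|\le C\Lambda$, $\|P(D)\|\le C\Lambda$, $\|Q(D)\|\le C\Lambda$ and $\|Q(D)P(D)-\mathrm{Id}\|\le1/d$.
\end{lemma}

The Newton step adds to $Tf$ a scalar that is computed from the residual:
\[
c_f=(Q(D)-\mathrm{Id})\,\ol{(Tf-f)}\in\cH .
\]

\begin{theorem}[Contraction]\label{thm:contract}
Let $f=x+\delta$ be a field with values in $[-\theta,\Lambda+\theta]$. Suppose that $|\delta|_U\le5\theta$ for all $U$ and all graphs. Then
\[
\|Tf+c_f\one-x\|_*+\|c_f\|\le C\Lambda^3\theta\,\|\delta\|_*+\nu .
\]
\end{theorem}

Both statements are proved in Section~\ref{sec:contract}.

\subsection{Tests and the Algorithm}\label{sec:alg}
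The contraction is only local. On rare subgraphs an estimate may move far from $x$, and then Theorem~\ref{thm:contract} says nothing. Checking all vertices at each level of the recursion would take quasi-polynomial time. Instead we test an estimate on a few vertices, and fall back to an older estimate if it fails. Older estimates are cheaper to evaluate, so we can test them on more vertices.

Let $m=\lceil d^{C_1}\rceil$, where $C_1$ is a large absolute constant. The coins come in independent blocks $\omega_1,\omega_2,\dots$. Each block contains $m$ \emph{test vertices}, and vertices $w_{a,j}$ for $1\le a\le m$ and $1\le j\le L+1$. All of these are independent and uniform in $V$.

The algorithm has two versions. In the first, $\hat T=T$. In the second, each block also contains $m$ uniformly random orderings of $V$, and $\hat T$ averages \eqref{eq:T} over only the $m$ induced orderings.

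Start from $g_0=\alpha\one$. For $t\ge0$, define the fields $f_t$ and $g_{t+1}$ as follows.
\begin{enumerate}
\item \emph{Test.} For $j\le t$, evaluate the formula for $|g_j-\alpha\one|_U$ with the average over $V$ replaced by the average over the test vertices of $\omega_{j+1},\dots,\omega_{t+1}$. Say that $g_j$ \emph{passes} at $U$ if the result is at most $3\theta$. Set $f_t(U,\cdot)=g_j(U,\cdot)$ for the largest $j\le t$ that passes. Note that $g_0$ always passes.
\item \emph{Step.} Using block $\omega_{t+1}$, put $\hat r=\hat Tf_t-f_t$ and
\[
\hat c(U)=\frac1m\sum_{a=1}^m\sum_{j=1}^Lq_j\,\hat r(U-w_{a,1}-\dots-w_{a,j},\,w_{a,j+1}).
\]
Set $g_{t+1}=\hat Tf_t+\hat c\,1[|\hat c|\le\theta]\,\one$.
\end{enumerate}
All these fields take values in $[-\theta,\Lambda+\theta]$, and $g_j$ depends only on the first $j$ blocks. They are evaluated recursively, on demand. The output is $\hat p_v=1-e^{-g_t(V,v)}$. The deterministic algorithm is the first version, with its coins fixed to be the vertices $1,2,3,\dots$ in order.

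\section{Convergence of the Estimates - Proof of Theorem \ref{thm:marg}}

In this section expectations include the coins. Let $\beta_t=\Pr[\,|f_t-x|_{\bU}>5\theta\,]$ and $\kappa=d^{-1/7}$.

\begin{lemma}\label{lem:step}
We have $\cE(g_{t+1})\le\frac\kappa2\,\cE(f_t)+d^{C}\beta_t+\nu$, where $C$ does not depend on $C_1$.
\end{lemma}

\begin{proof}
Write $f=f_t$. This field is independent of the coins used in the step. Let $\delta(U,\cdot)=(f-x)(U,\cdot)$ if $|f-x|_U\le5\theta$, and let $\delta(U,\cdot)=0$ otherwise. The field $f^\circ=x+\delta$ satisfies the hypotheses of Theorem~\ref{thm:contract} for each value of the coins. Moreover,
\[
\|\delta\|_*^2\le25\,\cE(f),\qquad \|f-f^\circ\|_*^2\le d^C\beta_t .
\]

For every field $h$ we have $\ol{h^2}(U)\le|h|_U^2\le2d^2\,\ol{h^2}(U)$. By Cauchy--Schwarz and \eqref{eq:dom}, $\|\Sigma h\|^2\le Cd^2\,\E\ol{h^2}(\bU)$. Since $F$ is $1$-Lipschitz, Lemma~\ref{lem:symbol} shows that the maps $f\mapsto Tf$ and $f\mapsto c_f$ are $d^C$-Lipschitz in our norms.

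In the second version, $\hat Tf-x$ is an average of $m$ conditionally independent unbiased estimates of $Tf-x$. Each has mean square at most $\|\Sigma(f-x)\|^2$. Similarly, $\hat c$ is an average of $m$ conditionally independent unbiased estimates of $(Q(D)-\mathrm{Id})\bar{\hat r}$. By \eqref{eq:dom} and $(1-\gamma)^{-L}\le C$, each has mean square at most $d^C\|\hat r\|_*^2\le d^{C'}\|f-x\|_*^2$. Hence
\[
\|\hat Tf-Tf\|_*+\|\hat c-c_f\|\le d^Cm^{-1/2}\|f-x\|_* .
\]
If $C_1$ is large, these bounds and Theorem~\ref{thm:contract} for $f^\circ$ give
\[
\|\hat Tf+\hat c\one-x\|_*+\|\hat c\|\le C\Lambda^3\theta\|\delta\|_*+d^C\beta_t^{1/2}+\nu .
\]
Finally, $\min\{|g_{t+1}-x|_U,\theta\}^2\le|\hat Tf+\hat c\one-x|_U^2+\hat c(U)^2$, whether or not $|\hat c(U)|\le\theta$. The lemma follows because $\Lambda^6\theta^2=o(\kappa)$ as $d\to\infty$.
\end{proof}

\begin{lemma}\label{lem:test}
We have
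\[
\cE(f_t)\le\sum_{j=0}^tm^{-(t-j)}\cE(g_j)+\nu,\qquad
\beta_t\le\theta^{-2}\sum_{j=0}^tm^{-(t-j+1)}\cE(g_j)+\nu .
\]
\end{lemma}

\begin{proof}
Call the test of $g_j$ \emph{wrong} if its result differs from $|g_j-\alpha\one|_{\bU}$ by more than $\theta$. This test uses $(t-j+1)m$ vertices, which are independent of $G$, $\bU$ and $\omega_1,\dots,\omega_j$. By Hoeffding's inequality, it is wrong with conditional probability at most $4e^{-(t-j+1)m/d^4}\le m^{-(t-j+1)}$. At a cost of $\nu$, we may assume that $\bU$ is regular.

Let $j\le t$ be the largest index such that $g_j$ passes or $|g_j-x|_{\bU}\ge\theta$. In either case,
\[
\min\{|f_t-x|_{\bU},\theta\}\le\min\{|g_j-x|_{\bU},\theta\}.
\]
If $j<t$, then $g_{j+1}$ fails although $|g_{j+1}-\alpha\one|_{\bU}<2\theta$, so its test is wrong. Given $G$, $\bU$ and the first $j+1$ blocks, this has probability at most $m^{-(t-j)}$. Summing over $j$ gives the first bound.

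If $|f_t-x|_{\bU}>5\theta$, then some $g_j$ with $|g_j-x|_{\bU}>5\theta$ passes. Its test is wrong, since $|g_j-\alpha\one|_{\bU}>4\theta$. As $\Pr[|g_j-x|_{\bU}>5\theta]\le\theta^{-2}\cE(g_j)$, the second bound follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:marg}]
\emph{Accuracy.} For $C_1$ large, the two lemmas give
\[
\cE(g_{t+1})\le\kappa\sum_{j=0}^t\kappa^{t-j}\cE(g_j)+\nu,
\]
with $\nu$ independent of $t$. By induction, $\cE(g_t)\le(2\kappa)^t+2\nu$. For $t\le cn$ with $c$ small, this is at most $2d^{-t/8}$. The fields are bounded and $\Pr[\bU=V]\ge\gamma$. Hence the error $\mathrm{Err}=\frac1n\sum_v(\hat p_v-p_v)^2$ satisfies $\E\,\mathrm{Err}\le d^{C-t/8}$. This is the required bound for the second version, which is the randomised algorithm.

\emph{Fixing the coins.} The first version uses a sequence $\omega$ of $\ell=tm(L+2)$ uniform vertices. If $c$ is small, then $\ell\le n/2$ and $\ell^2/n\le t$. So these vertices are distinct with probability at least $e^{-\ell^2/n}\ge e^{-t}$. Conditional on that event, the mean of $\mathrm{Err}$ is at most $e^td^{C-t/8}\le d^{C-t/10}$.

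Now $\mathrm{Err}$ does not change when $G$ and $\omega$ are relabelled together, and the law of $G$ is invariant under relabelling. So $\E[\mathrm{Err}\mid\omega]$ is the same for all sequences of distinct vertices. In particular, the bound holds for $\omega=(1,\dots,\ell)$.

\emph{Running time.} Let $\tau_t$ be the largest expected number of recursive calls needed to evaluate $g_t(U,v)$. The expectation is over $G$, and the maximum is over $U$, $v$ and the coins. Evaluating $f_t(U,v)$ takes at most $(t-j+1)m+1$ evaluations of $g_j$ for each $j\le t$.

Evaluating $\hat Tf_t(U,v)$ at a vertex of degree $k$ takes $k2^{k-1}$ evaluations of $f_t$ in the first version, and $mk$ in the second. The means of these numbers are at most $de^d$ and $md$. The edges at $v$ determine which evaluations are made, whereas the cost of each depends only on $G[U-v]$. One step uses at most $1+mL$ evaluations of each of $\hat Tf_t$ and $f_t$. Therefore
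\[
\tau_{t+1}\le M\sum_{j=0}^t(t-j+1)\tau_j,
\]
where $M=d^Ce^d$ in the first version and $M=d^C$ in the second. It follows that $\tau_t\le(4M)^t$.

Apart from recursion, a call takes $n^C$ arithmetic operations when $\Delta!\le n^2$. We compute with $O(n)$ bits and round each term before forming sums. This preserves the symmetry under relabelling, and only adds a term $\nu$ in Lemma~\ref{lem:step}.
\end{proof}

\section{Contraction in Mean Square - Proof of Theorem \ref{thm:contract}}\label{sec:contract}

Let $f=x+\delta$ be as in Theorem~\ref{thm:contract}, and let $\sigma=\|\delta\|_*$. Then $\|\bar\delta\|\le\sigma/d$ and $\E\ol{\delta^2}(\bU)\le d^{-6/5}\sigma^2$. In the cavity experiment, write
\[
\Sigma\delta=M+B,\qquad B=\sum_{i\le K}\bar\delta(U_i).
\]
Given $\bU$, $v$, $K$ and the edges avoiding $v$, the variable $M$ is a sum of martingale differences. So \eqref{eq:dom} gives
\begin{equation}\label{eq:MB}
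\|M\|\le Cd^{-1/10}\sigma\le C\theta\sigma,\qquad \|B\|\le C\sigma .
\end{equation}

The theorem rests on two lemmas. The first linearises the recursion. The second shows that, after averaging over $v$, deleting part of the neighbourhood of $v$ has nearly the same effect as deleting a uniformly random set.

\begin{lemma}\label{lem:lin}
We have $F(\Sigma f)-F(\Sigma x)=-\alpha B+R$, where $\|R\|\le C\Lambda^2\theta\sigma/d+\nu$.
\end{lemma}

\begin{lemma}\label{lem:star}
For every $h\in\cH$,
\[
\Big\|\,\E\Big[\sum_{i\le K}h(U_i)\,\Big|\,G,\bU\Big]-\Theta(D)h(\bU)\Big\|\le C\sqrt d\,\|h\| .
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:contract}]
By Lemma~\ref{lem:lin} and Jensen's inequality,
\begin{equation}\label{eq:fluct}
\big(\E\,\ol{(Tf-x)^2}(\bU)\big)^{1/2}\le C\Lambda\sigma/d+\nu .
\end{equation}
Also, $\ol{(Tf-x)}(\bU)=\E[1[v\in\bU](R-\alpha B)\mid G,\bU]$. By Cauchy--Schwarz, dropping the indicator from the term $\alpha B$ changes this by at most $\alpha\sqrt\eta\,\|B\|+\nu$ in norm. Lemma~\ref{lem:star} with $h=\bar\delta$ then gives
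\[
\ol{(Tf-x)}=-\alpha\Theta(D)\bar\delta+\rho,\qquad \|\rho\|\le C\Lambda^2\theta\sigma/d+\nu .
\]
So the residual $r=Tf-f$ satisfies $\bar r=-P(D)\bar\delta+\rho$. By Lemma~\ref{lem:symbol}, $\|c_f\|\le C\Lambda^2\sigma/d+\nu$. Moreover,
\[
\ol{(Tf-x)}+c_f=\bar\delta+Q(D)\bar r=\big(\mathrm{Id}-Q(D)P(D)\big)\bar\delta+Q(D)\rho ,
\]
which has norm at most $C\Lambda^3\theta\sigma/d+\nu$. The average of the field $Tf+c_f\one-x$ differs from this by $(1-|U|/n)c_f$, which has norm at most $\eta\|c_f\|+\nu$. This bounds the second part of the norm $\|\cdot\|_*$ as required. By \eqref{eq:fluct} and the bound on $c_f$, the first part is at most $C\Lambda^2d^{-2/5}\sigma+\nu$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:symbol}}
We first show that $|P(z)|\ge1/(64\Lambda)$ for $|z|\le1$.

If $|1-z|\le1/(2d)$, then $ze^{-ds(1-z)}$ has positive real part for all $s\in[0,1]$. Hence $\mathrm{Re}\,P(z)\ge1$.

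Otherwise, let $w=ze^{-d(1-z)}$. Then $|w|\le1$ and
\[
(1-z)P(z)=(1-\alpha)(1-z)+\alpha(1-w).
\]
If $\alpha|1-w|\le|1-z|/4$, this gives $|P(z)|\ge1/2$. If not, take real parts, and use $\mathrm{Re}(1-z)\ge0$ and $\mathrm{Re}(1-w)\ge|1-w|^2/2$. We obtain
\[
|P(z)|\ge\frac{\alpha|1-w|^2}{2|1-z|}\ge\frac{|1-z|}{32\alpha}\ge\frac1{64W}\ge\frac1{64\Lambda}.
\]

On the disc $|z|\le1+d^{-2}$ we have $|P|\le C\Lambda$ and $|P'|\le C\Lambda d$. Hence $|1/P|\le100\Lambda$ on this disc. By Cauchy's estimate, the $j$th Taylor coefficient of $1/P$ has modulus at most $100\Lambda(1+d^{-2})^{-j}$. It follows that $|Q-1/P|\le C\Lambda d^2e^{-d/2}$ on $|z|\le1+\gamma$. Since $\|D\|\le1+\gamma$, the operator bounds follow from von Neumann's inequality (Lemma~\ref{lem:vn}). \qed

\subsection{Proof of Lemma \ref{lem:star}}
Let $u_1,\dots,u_K$ arrive at the points of a Poisson process of rate $d$ on $[0,1]$. Let $N_s$ be the set of vertices other than $v$ that have arrived by time $s$. The difference
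\[
\sum_{i\le K}h(U_i)-d\int_0^1h(\bU-v-N_s)\,\mathrm ds
\]
is a compensated Poisson integral. By \eqref{eq:dom}, its second moment is at most $Cd\|h\|^2$. So we may replace the sum by the integral.

Fix $\bU=U$ and $s\in(0,1)$. For each value of $v$, let $h_v=h(U-v-N_s)$. Let $\nabla_v=\mathrm{Id}-\E[\,\cdot\mid G-v]$, acting on functions of $G$. We have
\[
\frac1n\sum_v\E[h_v\mid G-v]=De^{-ds(\mathrm{Id}-D)}h(U),
\]
and $d$ times the integral of the right side over $s$ is $\Theta(D)h(U)$. Since $\int_0^1(s(1-s))^{-1/2}\mathrm ds=\pi$, by \eqref{eq:dom} it suffices to prove
\begin{equation}\label{eq:stargoal}
\Big\|\frac1n\sum_v\nabla_v\E[h_v\mid G]\Big\|^2\le\frac{C}{s(1-s)d}\cdot\frac1n\sum_v\E h_v^2 .
\end{equation}

We argue by duality. Let $\varphi$ be any function of $G$, and put
\[
\varphi_v=\E\big[\nabla_v\varphi\,\big|\,N_s,\ G[V-v-N_s]\big].
\]
The variable $h_v$ is determined by this conditioning. So the inner product of $\varphi$ with the function inside the norm in \eqref{eq:stargoal} equals $\frac1n\sum_v\E[\varphi_vh_v]$. It remains to show that
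\begin{equation}\label{eq:dual}
\frac1n\sum_v\E\varphi_v^2\le\frac{C}{s(1-s)d}\,\E\varphi^2 .
\end{equation}

For a set $H$ of vertex pairs, let $V(H)$ be the set of their endpoints, and let
\[
\chi_H=\prod_{e\in H}\frac{1[e\in E]-p}{\sqrt{p(1-p)}} .
\]
These functions form an orthonormal basis. Write $\nabla_v\varphi=\sum_H\psi_{v,H}\chi_H$, where $H$ ranges over sets of pairs avoiding $v$, and $\psi_{v,H}$ is a function of the neighbourhood $N_1$ of $v$. Then
\[
\varphi_v=\sum_H1[N_s\cap V(H)=\emptyset]\ \E[\psi_{v,H}\mid N_s]\ \chi_H ,
\]
and the terms are orthogonal.

The map $\psi\mapsto1[N_s\cap V(H)=\emptyset]\,\E[\psi\mid N_s]$ is a tensor product of maps indexed by the vertices $u\ne v$. For $u\notin V(H)$, the factor is a conditional expectation and has norm $1$. For $u\in V(H)$, let $p_s=1-e^{-ds/n}$. By Cauchy--Schwarz, the factor has squared norm
\[
\frac{(p-p_s)^2/p+1-p}{1-p_s}=1-\frac{p_s(p-p_s)}{p(1-p_s)}\le e^{-a},\qquad a=\frac{s(1-s)d}{2n}.
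\]
Here we used $p_s\ge sp$ and $p-p_s\ge(1-s)d/(2n)$. Therefore $\E\varphi_v^2\le\sum_He^{-a|V(H)|}\,\E\psi_{v,H}^2$.

Now expand $\varphi=\sum_{H'}\hat\varphi(H')\chi_{H'}$, and let $H'-v$ be $H'$ without the pairs containing $v$. The last bound gives
\[
\frac1n\sum_v\E\varphi_v^2\le\sum_{H'}\hat\varphi(H')^2\,\frac1n\sum_{v\in V(H')}e^{-a|V(H'-v)|}.
\]
Let $k=|V(H')|$. Then $|V(H'-v)|$ equals $k-1$ minus the number of leaves of $H'$ adjacent to $v$. There are at most $k$ leaves in all. So all but at most two vertices $v$ satisfy $|V(H'-v)|\ge k/2-1$. The factor multiplying $\hat\varphi(H')^2$ is thus at most
\[
\frac2n+\frac kn\,e^{a-ak/2}\le\frac2n+\frac{C}{an}\le\frac{C'}{s(1-s)d}.
\]
This proves \eqref{eq:dual}. \qed

\subsection{Proof of Lemma \ref{lem:lin}}
In this subsection, $q$ denotes a quantity that is smaller than every fixed power of $1/d$ as $d\to\infty$. Put
\[
y=\Sigma x,\qquad y^\theta=\Sigma\min\{x,\theta\},\qquad \cB=\{y^\theta<W-\tfrac12\}\cup\{K>2d\}.
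\]
The error $\delta$ is arbitrary. So we must first show that it cannot concentrate on the occasions when $y$ is far from $W$.

\begin{lemma}\label{lem:decouple}
We have
\[
\|1_{\cB}\,\Sigma\delta\|\le d^{-5}\sigma+\nu,\qquad \big\|\min\{1,|y-W|\}\,B\big\|\le C\Lambda\theta\sigma+\nu .
\]
\end{lemma}

\begin{proof}
We use $(\Sigma\delta)^2\le K\sum_{i\le K}\delta(U_i,u_i)^2$ and $B^2\le K\sum_{i\le K}\bar\delta(U_i)^2$, and treat each $i$ separately.

Let $\cA_i$ be the event that $|K-d|>d^{2/3}$, or that $u_j\notin U_j$ for some $j<i$. If $U_j$ is large, then $u_j\notin U_j$ has conditional probability at most $\eta$, and in that case the deletion of $u_j$ has no effect. So \eqref{eq:dom} and the Poisson tail bound give, for bounded $h\ge0$ as in \eqref{eq:dom},
\[
\E\Big[K\sum_{i\le K}1_{\cA_i}\,h(U_i,u_i)\Big]\le(q+Cd^3\eta)\,\E\bar h(\bU)+\nu .
\]
This contribution is within both bounds.

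Let $\cG_i$ be generated by $K,\bU,v,u_1,\dots,u_{i-1}$ and $G[U_i]$. It determines $\cA_i$ and $\bar\delta(U_i)$. Together with $u_i$, it determines $\delta(U_i,u_i)$. We show that on $\{i\le K\}\setminus\cA_i$, after discarding an event of probability $\nu$,
\begin{equation}\label{eq:condgoal}
\Pr[\cB\mid\cG_i,u_i]\le q,\qquad \E[\min\{1,|y-W|\}^2\mid\cG_i]\le C\Lambda^2\theta^2 .
\end{equation}
Together with \eqref{eq:dom}, this proves the lemma.

Let $x^\circ(U,\cdot)=x(U,\cdot)$ if $U$ is regular, and let $x^\circ(U,\cdot)$ be the constant $\alpha$ on $V$ otherwise. Every set that occurs below is independent of the edges it spans, and is large with probability $1-\nu$. By Theorem~\ref{thm:reg}, replacing $x$ by $x^\circ$ along the lists below therefore changes nothing, outside an event of probability $\nu$. For every $U$ we have
\[
|d\,\ol{x^\circ}(U)-W|\le2\theta,\qquad d\,\ol{(x^\circ)^2}(U)\le\theta^2,\qquad d\,\ol{(x^\circ-\theta)_+}(U)\le\theta .
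\]

\emph{Deleting vertices.} Fix the graph and a set $U$. Let $w_1,\dots,w_k$ be independent uniform vertices, and let
\[
Y=\sum_{j\le k}x^\circ(U-w_1-\dots-w_{j-1},w_j).
\]
Let $Y^\theta$ be the same sum with each term truncated at $\theta$. Split each sum into a martingale and its compensator. The three bounds above, and Freedman's inequality (Lemma~\ref{lem:freedman}), give
\begin{equation}\label{eq:forward}
\E(Y-k\alpha)^2\le C\theta^2(1+k/d)^2,\qquad \Pr[Y^\theta\le k\alpha-\tfrac18]\le q\quad\text{if }k\le2d .
\end{equation}
This controls the terms of $y$ and $y^\theta$ with index at least $i$, given $\cG_i$. It also controls those with index greater than $i$, given $\cG_i$ and $u_i$.

\emph{Adding vertices.} For $j=i-1,\dots,1$ in turn, reveal the edges from $u_j$ to $U_{j+1}$, using an independent Poisson list as in the cavity experiment. These edges are independent of $\cG_i$ and of $u_i,u_{i+1},\dots$. Outside the discarded event, $x(U_j,u_j)=F(Y_j)$. Here $Y_j$ is a sum as in \eqref{eq:forward} that starts from $U_{j+1}$ and has $\mathrm{Poisson}(d)$ terms. Given all that has been revealed before,
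\[
\E(Y_j-W)^2\le C\theta^2,\qquad \Pr[F(Y_j)>3\alpha]\le q .
\]
The second bound uses $F(z)\le\alpha e^{W-z}$.

Since $|F'|\le F$, the function $\min\{F,3\alpha\}$ is $3\alpha$-Lipschitz. It equals $\log(1+\alpha)$ at $W$. So $\min\{F(Y_j),3\alpha\}$ has conditional mean within $C\alpha\theta$ of $\alpha$. By Azuma's inequality, with conditional probability $1-q$, every term of $y$ with index $j<i$ is at most $3\alpha\le\theta$, and these terms sum to within $C\Lambda\theta$ of $(i-1)\alpha$.

Finally, $|K\alpha-W|\le\theta$ off $\cA_i$. Combining the two parts gives the second bound in \eqref{eq:condgoal}. For the first, drop the $i$th term of $y^\theta$, which is nonnegative. With conditional probability $1-q$, the rest is at least $(K-1)\alpha-C\Lambda\theta-\frac18\ge W-\frac12$.
\end{proof}

Next we bound the probability that $\Sigma f$ is much smaller than $y^\theta$. Let $\delta'=\max\{\delta,-2\theta\}$. Since $f\ge-\theta$, we have $f\ge\min\{x,\theta\}+\delta'$. Let $M'$ be the martingale part of $\Sigma\delta'$. Since $\delta'\ge\delta$,
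\begin{equation}\label{eq:lower}
\Sigma f\ge y^\theta+B+M' .
\end{equation}
Suppose that $K\le2d$. The hypothesis $|\delta|_U\le5\theta$ implies that $|B|\le10\theta$. It also implies that the increments of $M'$ are at least $-3\theta$, and that their conditional variances sum to at most $\theta^2$.

Let $\cB'=\{K\le2d,\ M'\le-\frac14\}$. By Kolmogorov's inequality, the martingale reaches $-\frac18$ or below with probability at most $64\|M'\|^2\le\sigma^2$. When it first does so, its value is at least $-\frac18-3\theta$. By Freedman's inequality, it then drops by a further $\frac1{10}$ with conditional probability at most $q$. Hence
\begin{equation}\label{eq:Bprime}
\Pr[\cB']\le q\,\sigma^2 .
\end{equation}

Let $R_0=F(\Sigma f)-F(y)+\alpha\Sigma\delta$. On $\cB$ we have $|R_0|\le2|\Sigma\delta|$. On $\cB'$ we have $|R_0|\le C\Lambda^2$. Off both events, $y$ and $\Sigma f$ are at least $W-1$, by \eqref{eq:lower}. For $z>W-1$,
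\[
-F'(z)=\frac{\alpha e^{W-z}}{1+\alpha e^{W-z}},\qquad\text{so}\qquad |F'(z)+\alpha|\le C\alpha\big(\min\{1,|z-W|\}+\alpha\big).
\]
Off $\cB\cup\cB'$, the mean value theorem and $|B|\le10\theta$ therefore give
\begin{align*}
|R_0|&\le C\alpha\big(\min\{1,|y-W|\}+\min\{1,|M+B|\}+\alpha\big)\,|M+B|\\
&\le C'\alpha\big(|M|+\theta|B|+\min\{1,|y-W|\}\,|B|\big).
\end{align*}
By \eqref{eq:MB}, Lemma~\ref{lem:decouple}, \eqref{eq:Bprime} and $\alpha\le\Lambda/d$, we get $\|R_0\|\le C\Lambda^2\theta\sigma/d+\nu$. The same bound holds for $R=R_0-\alpha M$. \qed

\section{Condensation and Regularity - Proofs of Theorems \ref{thm:cond} and \ref{thm:reg}}\label{sec:cond}

Let $\zeta=d^{-1/5}$, $\lambda^\pm=e^{\pm\zeta}\lambda_*$, and $\psi(a)=\log a+da/2$. As a function of $\log\lambda$, the quantity $W$ has derivative in $(0,1)$. Likewise $\psi(\alpha)=\frac12\log(W\lambda/d)$ has derivative in $(\frac12,1)$. Therefore
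\begin{equation}\label{eq:window}
\psi(\alpha(\lambda^-))\le1-\zeta/2,\qquad \psi(\alpha(\lambda^+))\ge1+\zeta/2,\qquad \alpha(\lambda^+)-\alpha(\lambda^-)\le2\zeta/d .
\end{equation}

If $\lambda<d^{-2}$, then $x$ and $\alpha$ lie in $[0,d^{-2}]$, so $|x-\alpha\one|_U\le\theta$ for every $U$. The model is also uncondensed, because $|I|$ is dominated by a $\mathrm{Bin}(n,\lambda)$ variable. So from now on let $d^{-2}\le\lambda\le\lambda^+$. Fix a set $U$ of size $N\ge(1-d^{-20})n$.

Let $Z_k$ be the total weight of the independent sets of size $k$ in $G[U]$. Define
\[
\phi(a)=a\log(e\lambda/a)-da^2/2 .
\]
We have $\phi'(\alpha)=0$ and $\phi''(a)=-d-1/a$. Since $\E Z_k=\binom Nk\lambda^ke^{-d\binom k2/n}$, for $k=an$ we have
\begin{equation}\label{eq:first}
\E Z_k\le e^{n\phi(a)+d/2},\qquad\text{and}\qquad \E Z_k\ge e^{n(\phi(a)-d^{-1.9})}\quad\text{if }a\le3b .
\end{equation}

\subsection{Pairs of Independent Sets}
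Let $Z_{k_1,k_2,j}$ be the total weight of the pairs of independent sets in $G[U]$ that have sizes $k_1,k_2$ and share $j$ vertices.

\begin{lemma}\label{lem:pairs}
Let $k_1,k_2\le k=an$ be integers, with $a\le3b$. Then $\E Z_{k_1,k_2,j}\le n^3e^{-\chi j}\,\E Z_{k_1}\E Z_{k_2}$ in each of the following cases:
\begin{enumerate}
\item $200b^2\le j/n\le b$ and $\chi=1$;
\item $j/n\ge b$, $\psi(a)\le1-\zeta/4$ and $\chi=\zeta/8$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $j\le k$. The ratio $\E Z_{k_1,k_2,j}/(\E Z_{k_1}\E Z_{k_2})$ equals $e^{d\binom j2/n}$ times the probability that two uniform subsets of $U$, of sizes $k_1$ and $k_2$, share $j$ vertices. That probability is at most
\[
\frac{(k!/(k-j)!)^2}{j!\,(N-k)^j}.
\]
Let $z=j/n$, $s=j/k$, and $h(s)=\frac{1-s}s\log\frac1{1-s}\in[0,1]$. Stirling's bounds give $k!/(k-j)!\le ek\,(k/e)^je^{jh(s)}$ and $j!\ge(j/e)^j$. So the ratio is at most $n^3e^{ju}$, where
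\[
u=\log(a^2/z)+dz/2-1+2h(s)+Cb .
\]
The function $\log(a^2/z)+dz/2$ is convex in $z$. It is at most $-3$ at both $z=200b^2$ and $z=b$. This proves (1).

In case (2) we have $s\ge1/3$ and $da\ge\log d$. Put $r=1-s$. Then $\log(1/s)\le3r$ and $h(s)\le r\log(1/r)+r$. Therefore
\begin{align*}
u&=\psi(a)-1+\log(1/s)+2h(s)-rda/2+Cb\\
&\le-\zeta/4+r\big(5+2\log(1/r)-\tfrac12\log d\big)+Cb\ \le\ -\zeta/4+C'd^{-1/4}\ \le\ -\zeta/8.\qedhere
\end{align*}
\end{proof}

Set $\Gamma=d^{-1.49}$ if $\lambda\le\lambda^-$, and $\Gamma=5d^{-1.4}$ otherwise. Set $\xi=3\sqrt{\Gamma/d}$.

\begin{lemma}\label{lem:structure}
Let $I,J$ be independent samples from $\mu_{G[U],\lambda}$. With probability $1-\nu$ over $G,I,J$, we have $\big||I|/n-\alpha\big|\le\xi$ and $|I\cap J|/n\notin[4\Gamma,b]$. If $\lambda\le\lambda^-$, then also $|I\cap J|<bn$ with probability $1-\nu$.
\end{lemma}

\begin{proof}
We first show that, with probability $1-\nu$,
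\begin{equation}\label{eq:free}
\log Z(U)\ge n(\phi(\alpha)-\Gamma).
\end{equation}
Let $a_1=\min\{\alpha,\alpha(\lambda^-)\}$ and $k=\lfloor a_1n\rfloor$. By \eqref{eq:window}, Lemma~\ref{lem:pairs} applies to all overlaps $j\ge200b^2n$. Hence
\[
\frac{\E Z_k^2}{(\E Z_k)^2}\le e^{d(200b^2)^2n/2}+n^4\le e^{d^{-2.99}n}.
\]
By the Paley--Zygmund inequality, $Z(U)\ge\frac12\E Z_k$ with probability at least $\frac14e^{-d^{-2.99}n}$.

Changing the edges at one vertex changes $\log Z(U)$ by at most $\Lambda$. By McDiarmid's inequality (Lemma~\ref{lem:mcd}), $\log Z(U)$ deviates from its mean by more than $\Lambda d^{-1.495}n$ with probability at most $2e^{-2d^{-2.99}n}$. Comparing the two bounds shows that, with probability $1-\nu$,
\[
\log Z(U)\ge\log\E Z_k-2\Lambda d^{-1.495}n-1 .
\]
If $a_1\ne\alpha$, then $\phi(\alpha)-\phi(a_1)\le d(2\zeta/d)^2=4d^{-1.4}$. Together with \eqref{eq:first}, this proves \eqref{eq:free}.

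Since $\phi''\le-d$, the sets with $\big||I|/n-\alpha\big|>\xi$ have expected total weight at most $n^2e^{n(\phi(\alpha)-4\Gamma)}$. By Lemma~\ref{lem:pairs}(1), the pairs of remaining sets with $|I\cap J|/n\in[4\Gamma,b]$ have expected total weight at most $n^Ce^{n(2\phi(\alpha)-4\Gamma)}$.

If $\lambda\le\lambda^-$, then $d\xi=3d^{-0.245}$, so $\psi(\alpha+\xi)\le1-\zeta/4$. Also $\zeta b/8\ge4\Gamma$. By Lemma~\ref{lem:pairs}(2), the same weight bound then holds for overlaps at least $bn$. All the claims now follow from Markov's inequality and \eqref{eq:free}.
\end{proof}

\subsection{Regularity and the Location of the Threshold}

\begin{lemma}\label{lem:uncond}
Suppose that the model is uncondensed at some $\lambda\in[d^{-2},\lambda^+]$. There is $\eta\in(0,d^{-20})$ such that the following holds, uniformly over fixed sets $U$ with $|U|\ge(1-\eta)n$ and over fugacities $\lambda'\in[d^{-2},\lambda^+]$ with $|\log(\lambda'/\lambda)|\le\eta$. With probability $1-\nu$, at fugacity $\lambda'$,
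\[
\ol{x^2}(U)\le d^{-1.39}\qquad\text{and}\qquad |x-\alpha\one|_U\le\theta .
\]
\end{lemma}

\begin{proof}
The weights of an independent set at $\lambda$ and at $\lambda'$ differ by a factor of at most $e^{\eta n}$. Also $Z(U)\ge e^{-\Lambda\eta n}Z(V)$. So the Gibbs probability of $|I\cap J|\ge bn$ in $G[U]$ at $\lambda'$ is at most $e^{(4+2\Lambda)\eta n}$ times the same probability in $G$ at $\lambda$. For small $\eta$, its mean is therefore $\nu$.

Let $\pi=1-e^{-x}$ be the field of marginals at $\lambda'$. Then $n\bar\pi(U)$ and $n\ol{\pi^2}(U)$ are the Gibbs averages of $|I|$ and $|I\cap J|$. By Lemma~\ref{lem:structure} and Markov's inequality, with probability $1-\nu$,
\[
|\bar\pi(U)-\alpha|\le7d^{-1.2},\qquad \ol{\pi^2}(U)\le21d^{-1.4}.
\]
We have $x\le(1+\Lambda)\pi$ and $0\le x-\pi\le x^2$. It follows that $\ol{x^2}(U)\le d^{-1.39}$ and $d\,|\bar x(U)-\alpha|\le8d^{-0.2}$. Hence $|x-\alpha\one|_U^2\le Cd^{-0.19}\le\theta^2$.
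\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cond}]
Lemma~\ref{lem:structure} with $U=V$ gives $\lcond\ge\lambda^-$. For the upper bound, suppose that the model is uncondensed at $\lambda=\lambda^+$.

Let $a_2=\alpha-\zeta/(2d)$. By \eqref{eq:window}, $\psi(a_2)\ge1+\zeta/8$. The expected number of independent sets of size $an$ is at most $e^{na(1-\psi(a))+d/2}$. So with probability $1-\nu$, every independent set has at most $a_2n$ vertices. By Lemma~\ref{lem:uncond} and $x\le\pi+x^2$, every fixed $U$ with $|U|\ge(1-\eta)n$ satisfies
\begin{equation}\label{eq:toosmall}
\E\bar x(U)\le a_2+d^{-1.39}+o(1)\le\alpha-\zeta/(4d).
\end{equation}
Run the cavity experiment with $V$ in place of $\bU$. By \eqref{eq:toosmall}, $\E\Sigma x\le W-\zeta/4+o(1)\le W$. The function $F$ is convex and decreasing on $[0,\infty)$, so
\[
\E\bar x(V)=\E F(\Sigma x)\ge F(W)=\log(1+\alpha)\ge\alpha-\alpha^2 .
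\]
This contradicts \eqref{eq:toosmall}, because $\alpha^2<\zeta/(4d)$. Hence $\lcond\le\lambda^+$.

Finally, at $\lambda_*$ we have $W^2e^W=e^2d^2$. So $W=(2+o_d(1))\log d$, which gives the asymptotic formula for $\lambda_*=e^2d/W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Let $\lambda<\lcond(d)$, so that $\lambda<\lambda^+$. Fugacities below $d^{-2}$ were handled at the start of this section. The model is uncondensed at every point of the compact interval $[d^{-2},\lambda]$. Cover this interval by finitely many of the neighbourhoods given by Lemma~\ref{lem:uncond}. Taking the smallest $\eta$ and the smallest exponential rate among them proves the theorem, uniformly over all fugacities up to $\lambda$.
\end{proof}

\appendix
\section{Standard Inequalities}

\begin{lemma}[\cite{vN51}]\label{lem:vn}
Let $D$ be an operator on a Hilbert space with $\|D\|\le r$, and let $\Psi$ be an entire function. Then $\|\Psi(D)\|\le\max_{|z|\le r}|\Psi(z)|$.
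\end{lemma}

\begin{lemma}[\cite{Fre75}]\label{lem:freedman}
Let $(M_i)_{i\le k}$ be a martingale with $M_0=0$. Suppose that its increments are at least $-a$, and that their conditional variances sum to at most $s^2$. Then for every $t>0$,
\[
\Pr\Big[\min_iM_i\le-t\Big]\le\exp\Big(-\frac{t^2}{2(s^2+at)}\Big).
\]
\end{lemma}

\begin{lemma}[\cite{McD89}]\label{lem:mcd}
Let $X$ be a function of at most $n$ independent variables. Suppose that changing one variable changes $X$ by at most $a$. Then $\Pr[\,|X-\E X|\ge t\,]\le2e^{-2t^2/(na^2)}$ for every $t>0$.
\end{lemma}

\end{document}
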